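# Stable big bang formation through bounces and spikes for the Einstein-scalar field system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the big bang singularity of every Kasner solution with nonconstant scalar field persists under smooth perturbations without symmetry, in $3+1$ dimensions. Earlier stability theorems require positive Kasner exponents, which excludes bounces. We make no assumption about the signs. Along every timeline, including those at spikes, the solution converges to a Kasner solution. Up to a small error, its exponents arise from the initial ones by finitely many reflections of Belinskii, Khalatnikov and Lifshitz (BKL), and generically they are nonnegative. The scalar curvature blows up along every causal curve, and there are particle horizons. The proof is by compactness and rigidity. A solution that emanates from an unstable Kasner solution has a Killing field, and an Ehlers transformation along that field removes one bounce.

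## 1 Introduction

In $3+1$ dimensions, a Lorentzian metric $g$ and a massless scalar field $\phi$ are governed by
$$\mathrm{Ric}_g=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0.\tag{1}$$
Belinskii and Khalatnikov [BK] predicted that a spacelike singularity of (1) forms in two stages. First, each observer sees a finite sequence of Kasner epochs separated by bounces. Then all Kasner exponents are positive and the solution settles down.

The second stage is well understood. Andersson and Rendall [AR] constructed analytic solutions from data at the singularity, and Nützi, Reiterer and Trubowitz [NRT] constructed smooth ones. Stability was proved by Rodnianski and Speck [RS] near the isotropic solution, and by Fournodavlos, Rodnianski and Speck [FRS] for all positive exponents, the *subcritical* range. Oude Groeniger, Petersen and Ringström [OPR] removed the need for a background solution. Complete asymptotics are in [FR], and localized theorems in [BO, BOZ, F]. All of these results are subcritical.

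To our knowledge, the published nonlinear theorems on bounces and spikes assume symmetry. Examples are [R1] for homogeneous spacetimes and [RW, R2, Li] for Gowdy spacetimes. Without symmetry, Petersen [P] has determined the unstable modes of the linearized vacuum equations on Kasner spacetimes.

This paper treats the first stage without symmetry and without excluding any timeline. Subsection 1.1 states the prediction, Subsection 1.2 our results, and Subsection 1.3 the obstacle and the method.

### 1.1 An informal conjecture

As in [NRT], the singularity lies in the future, at $\tau=+\infty$. The Kasner solutions with nonconstant scalar field are
$$g=-e^{-2H\tau}d\tau^2+\sum_i e^{-2p_i\tau}dx_i^2,\qquad \phi=\tau,\qquad H=H(p)=p_1+p_2+p_3,\tag{2}$$
where $p$ lies on the hyperboloid
$$\mathcal K=\{p_1p_2+p_2p_3+p_3p_1=1,\ H>0\}.$$
The usual exponents $p_i/H$ fill the open disc bounded by the vacuum Kasner circle. The subcritical range is the inscribed triangle.

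The BKL bounce in the first direction is
$$\beta_1p=(-p_1,\ p_2+2p_1,\ p_3+2p_1).$$
It changes $H$ by $2p_1$. Let $G$ be the group generated by $\beta_1$ and the permutations. It acts on $\mathcal K$ by integer Lorentz matrices, hence properly discontinuously. In particular
$$G_p=\{q\in Gp:\ H(q)\le H(p)\}$$
is finite.

**Conjecture** (informal, after [BK]). *Data that are locally close to (2), for arbitrary $p\in\mathcal K$, develop a spacelike curvature singularity. Each observer sees finitely many bounces, and generically they continue until no exponent is negative.*

### 1.2 Summary of the main results

Consider smooth constrained data $(\Sigma,h,\mathbf k,\phi,\dot\phi)$. Here $\dot\phi>0$ is the future normal derivative, and the second fundamental form $\mathbf k$ is positive for contraction. Set
$$N=1/\dot\phi,\qquad m=N^{-2}h,\qquad K=Nh^{-1}\mathbf k .$$
Unit length for $m$ is comparable to the size of a particle horizon. A *slice* is a data set on which $\phi$ is constant. A *timeline* is a timelike integral curve of the spacetime gradient of $\phi$, parametrized by $\tau=\phi$.

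**Definition 1.** Data are *$n$-close to $p$ at $x\in\Sigma$* if there is an embedding of the closed Euclidean ball of radius $n$, with $0\mapsto x$, under which $(m,K,d\log N,d\phi)$ differs from $(\delta,\operatorname{diag}p,0,0)$ by less than $1/n$ in $C^n$. Pointed data *converge to $p$* if, for each $n$, they are eventually $n$-close to $p$.

**Theorem 2.** *For all $H_*,\eta>0$ there is an $n$ with the following properties.*

a) *Timelines: Suppose the data are $n$-close to $p$ at $x$, and $H(p)\le H_*$. Then the timeline through $x$ exists for all $\tau\ge\phi(x)$ in the maximal globally hyperbolic development. The slices along it converge to some $q(x)\in\mathcal K$ within distance $\eta$ of $G_p$.*

b) *The singularity: Suppose $\Sigma$ is closed and the hypothesis of a) holds at every $x$, with $p$ depending on $x$. Then the timelines cover the future of $\Sigma$. The proper time $t$ remaining on a timeline tends to zero uniformly as $\tau\to\infty$. In orthonormal frames adapted to the timelines,*
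$$-\mathrm{Scal}_g\ge c\,t^{-2},\qquad |\mathrm{Riem}_g|\le C\,t^{-2}.$$
*Every future inextendible causal curve has $\tau\to\infty$ and finite future length, and its projection to $\Sigma$ along the timelines converges at a uniform exponential rate. In particular there are particle horizons, and there is no future $C^2$ extension.*

c) *Generic exponents: Give the set of slices on $\Sigma$ that satisfy the hypothesis of b) the $C^\infty$ topology. For a residual set of them, $q_1(x),q_2(x),q_3(x)\ge0$ on a residual set of $x\in\Sigma$.*

**Corollary 3.** *Convergence along every timeline and the conclusions of b) hold for a $C^\infty$ neighborhood of each of the following data.*

1. *The data of (2) on $\mathbb T^3$, for any $p\in\mathcal K$.*
2. *The data $(h,\Lambda\mathbf k)$ with $\Lambda$ sufficiently large, $\phi=0$, and $\dot\phi$ given by the Hamiltonian constraint. Here $(\Sigma,h)$ is any closed Riemannian 3-manifold, and $\mathbf k$ is any tensor with $\operatorname{div}\mathbf k=d\operatorname{tr}\mathbf k$ and $\operatorname{tr}\mathbf k>|\mathbf k|$.*

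*Proof.* The hypothesis of b) is open. In the first case it holds at a late time, when the torus is large for $m$, and Cauchy stability applies up to that time. In the second case $\Lambda^{-2}m$, $K$ and $d\log N$ converge smoothly as $\Lambda\to\infty$, and the limit of $K$ has eigenvalues in $\mathcal K$. ∎

The convergence in a) is not claimed to be uniform in $x$, and $q$ may be discontinuous. This is what happens at a permanent spike [RW].

### 1.3 Review of bounces and spikes

Let $p_1<0$ and set $w_i=H-p_i$. Near (2), one normalized structure coefficient of the spatial frame grows like $e^{-2p_1\tau}$. When it reaches size one it drives the bounce $\beta_1$. Spikes form where this coefficient vanishes. Its derivative of order $\alpha\in\mathbb N^3$, measured with $m$, behaves like $e^{-(2p_1+\alpha\cdot w)\tau}$. If such a derivative grows, then spatial derivatives become as large as time derivatives. The BKL approximation by ordinary differential equations fails, and one faces a large data problem.

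We use a blow-up argument to reduce this problem to *ancient* solutions, which converge to (2) as $\tau\to-\infty$. Three observations then apply.

- Since $2p_1+w_1>0$, no growing mode depends on $x_1$. Accordingly, every ancient solution has a Killing field (Lemma 12).
- The Ehlers transform along that field emanates from $\beta_1p$. By induction, every ancient solution other than (2) ends at a Kasner solution with smaller $H$ (Theorem 11).
- Neutral modes could make $p$ drift towards vacuum. A second order calculation shows that they decrease $H$ instead (Proposition 9).

Several ingredients are borrowed. The scalar field is used as time in [BO, BOZ], and our frame variables are rescalings of those in [FRS]. The linear theory in Subsection 4.1 is a first order counterpart of the polynomial mode expansion in [P]. The Ehlers transformation [G, S] has been used to produce explicit spikes [Lim, CL], and a related transformation is central to [RW, R2]. The group $G$ is that of the cosmological billiard [DHN]. The pattern of compactness and rigidity comes from dispersive equations [KM], and rescaling limits of the Einstein flow are studied in [Lo].

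## 2 Preliminaries

*Kasner parameters.* For $p\in\mathcal K$ and $\{i,j,k\}=\{1,2,3\}$,
$$w_jw_k=1+p_i^2,\qquad H=w_j+w_k-p_i,\qquad w_i=w_j+w_k-2p_i.\tag{3}$$
Hence $1/(2H)<w_i<2H$, and at most one $p_i$ is $\le0$. We identify $p$ with $\operatorname{diag}p$ and arrange $p_1=\min p_i$. Limits of slices are defined up to permutation.

*The time function.* Label points by $\tau=\phi$ and by their timeline, so that $g=N^2(-d\tau^2+m)$. Set $H=\operatorname{tr}K$ and $W=H-K$, and let $a$ be the spatial differential of $\log N$. The wave equation gives
$$\partial_\tau\log N=-H,\qquad \partial_\tau m=2mW.\tag{4}$$
Tensor norms, distances and $\nabla$ refer to $m$. Given a timeline $\gamma$, let $B_\tau(r)$ be the ball of radius $r$ about $\gamma(\tau)$. A union of these balls over $\tau$ is a *tube*.

*Horizons.* Causal curves have speed at most one. In a region where $W\ge w>0$, the distance $d(\tau)$ from $\gamma$ to a causal curve therefore satisfies
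$$-d'\le 1-wd.\tag{5}$$
If $K$ is close to $p$, we may take $w>1/(2H(p))$. Past directed causal curves then stay in any tube of radius at least $2H(p)$. They enter the tube of radius $2H(p)$ within a time controlled by their initial distance.

*Developments.* The *development* of a slice is the largest part of its maximal globally hyperbolic future development that is closed under passing to the past and on which $d\phi$ is timelike. We use two standard facts [CG, R3].

- The development of a relatively compact open piece of a level set embeds in the ambient development.
- Cauchy stability: if data converge smoothly on compact sets, then the solutions exist and converge smoothly on each compact subset of the development of the limit.

*Perron's theorem* [H, Chapter X]. Consider $\dot\xi=(D+o(1))\xi$ as $\tau\to+\infty$ or as $\tau\to-\infty$, with $D$ real and diagonal. For every nonzero solution, $\tau^{-1}\log|\xi|$ tends to an eigenvalue of $D$, and $\xi/|\xi|$ approaches the corresponding eigenspace. A basis of solutions realizes all eigenvalues with multiplicity.

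When slices converge along $\gamma$, the eigenvalues of $W$ converge and $\partial_\tau W\to0$. In a slowly rotating frame, the theorem thus applies to $\tau$-independent vectors and covectors at $\gamma$.

**Definition 4.** A pointed slice is *regular with limit $q$* if its timeline exists for all later $\tau$ in its development, and the slices along it converge to $q$. It is *$C$-regular* if in addition, on the timeline,
$$|K|+|\nabla K|+|a|+|\nabla a|+|\mathrm{Ric}_m|\le C,$$
and $W\ge1/C$ outside a set of times of measure at most $C$.

**Lemma 5** (Recognizing convergence). *Suppose that for every $r$, as $\tau\to\infty$, the ball $B_\tau(r)$ is eventually relatively compact and $\nabla K$, $a$, $\mathrm{Ric}_m$ tend to zero on it with all derivatives. Suppose the eigenvalues of $K$ on $\gamma$ tend to $q\in\mathcal K$. Then the slices converge to $q$, and $B_\tau(2H(q))$ is regular for large $\tau$.*

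*Proof.* For the first claim we must exclude geodesic loops at $\gamma$ of length at most $r$. At late times such a loop has no conjugate points, so it can be followed backwards in $\tau$. Its length then decreases exponentially, by (4). At a fixed earlier time there are no arbitrarily short loops, so eventually there are none of length at most $r$. The second claim follows from (5). ∎

## 3 The equations as seen from one timeline

### 3.1 A symmetric hyperbolic system

Let $e_i$ be an $h$-orthonormal Fermi frame, so $\partial_\tau e_i=K_{ij}e_j$. Set
$$E_i=Ne_i,\qquad \Gamma_{ijk}=h(\nabla^h_{E_i}e_j,e_k),\qquad b_j=a_j+\Gamma_{kjk},\qquad X=(\Gamma,b).$$
With $D_kK_{ij}=E_kK_{ij}-\Gamma_{kil}K_{lj}-\Gamma_{kjl}K_{il}$, every solution of (1) satisfies
$$\begin{aligned}
\partial_\tau K_{ij}&=E_k\Gamma_{(ij)k}-E_{(i}b_{j)}+X*X,\\
\partial_\tau\Gamma_{ijk}&=D_kK_{ij}-D_jK_{ik}-W_{il}\Gamma_{ljk},\\
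\partial_\tau b_j&=-D_kK_{kj}-3W_{jk}a_k-W_{kl}\Gamma_{ljk}.
\end{aligned}\tag{6}$$
Here $X*X$ is quadratic with constant coefficients. The first line is $\partial_\tau K=N^2\mathrm{Ric}_h-N\,\mathrm{Hess}_hN$. The second is the variation of the Levi-Civita connection. For the third, add the trace of the second to $\partial_\tau a_j=-E_jH-W_{jk}a_k$, and subtract twice the momentum constraint
$$D_kK_{kj}-E_jH+W_{jk}a_k=0.$$

For $u=(K,X)$, write (6) as $\partial_\tau u=\mathcal A^iE_iu+\mathcal B(u,u)$, with $\mathcal B$ bilinear. The constant matrices $\mathcal A^i$ are symmetric for the norm $|K|^2+\frac12|\Gamma|^2+|b|^2$, and $\nu_i\mathcal A^i$ has norm $|\nu|$.

The $X$-component of $\mathcal B(u,u)$ has the form $\Xi_KX$, with $\Xi_K$ linear in $K$. For $K=p$ this map is triangular in the variables $c_{ijk}=\Gamma_{ijk}-\Gamma_{jik}$ and $b_j$. Its diagonal entries are $p_i+p_j-p_k-H$ and $-3w_j$. So its eigenvalues are $-2p_i$, $-w_i$ and $-3w_i$. Only $-2p_1$, which belongs to $c_{231}$, can be nonnegative.

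### 3.2 Exponential coordinates

We allow the frame to be rotated by a matrix depending only on $\tau$. Then $\partial_\tau E_i=(\Omega_{ij}-W_{ij})E_j$ with $\Omega(\tau)$ antisymmetric.

Fix $p$ and $R>2H(p)$. On each slice use the coordinates $y\mapsto\exp(y^iE_i)\gamma(\tau)$ for $|y|\le R$, where $\exp$ is the time one flow. We call $u$, as a function of $y$, the *state*.

In these coordinates the timelines are generated by $U=\partial_\tau+V^iE_i$. Let $\theta^i$ be the coframe and let $C^i_{jk}$ be the structure functions of the $E_i$, which are linear in $X$. We have $\theta^i(y\cdot\partial)=y^i$. Contract the structure equation and the evolution equation of $\theta^i$ with $y\cdot\partial$ and integrate radially. This gives
$$\theta^i_\mu=\delta^i_\mu-I(C^i_{jk}y^j\theta^k_\mu),\qquad V^i=y^kI(W_{ik}+\Omega_{ik}+C^i_{jk}V^j),\tag{7}$$
where $If(y)=\int_0^1f(ty)\,dt$.

Let $\|\cdot\|_l$ be the $H^l$ norm on $|y|\le R$. For $l\ge2$ the operator $I$ is bounded on $H^l$, and $\|\partial^lIf\|_0\le\|\partial^lf\|_0$. For small $X$, (7) thus determines $E$ and $V=V^iE_i$ as smooth functions of $(u,\Omega)$, with no loss of derivatives. We obtain the closed equation
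$$\partial_\tau u=(\mathcal A^iE_i-V)u+\mathcal B(u,u)+\Omega\cdot u.\tag{8}$$
Its linearization at a constant $(K,0)$, with $\Omega=0$, is
$$L_Kf=\mathcal A^i\partial_if-(Wy)\cdot\partial f+(0,\Xi_Kf_X).$$

Write $u=(K_0,0)+z$ with $K_0=K|_{y=0}$. The operator $L_K$ annihilates the constants $(K',0)$, so it induces an operator $\bar L_K$ on the space of $z$.

We choose the rotation so that $K_0$ commutes with $p$. Let $\mathrm{pr}$ be the orthogonal projection onto the commutant of $p$. For $K_0$ near $p$, this gauge and the condition $\mathrm{pr}\,\Omega=0$ determine $\Omega=O(\|z\|_{C^1})$. Then
$$\partial_\tau K_0=\Pi z+\mathrm{pr}(X*X)|_{y=0},\qquad \partial_\tau z=\bar L_{K_0}z+O(z^2).\tag{9}$$
Here $\Pi z$ is $\mathrm{pr}$ of the $K$-component of $\mathcal A^i\partial_iz(0)$. The term $O(z^2)$ is a smooth map from $H^l$ to $H^{l-1}$ that vanishes to second order at $z=0$.

## 4 Estimates near a Kasner solution

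We take $s$ large and then $\delta$ small, depending on $p$ and $R$. Set
$$\mathcal N=\{|K_0-p|+\|z\|_{s+1}\le\delta\},\qquad J=\|z\|_s.$$
Constants do not depend on $\delta$ or on the length of a time interval.

### 4.1 Energy and spectrum

**Lemma 6** (Energy estimates). *While a state stays in $\mathcal N$, each $\|z\|_l$ is bounded in terms of its initial value, uniformly in time. A state that has stayed in $\mathcal N$ for a unit time can be continued within the development.*

*Let $f$ be one of the following: $z$; the difference of two states in $\mathcal N$; a solution of the linearization of (8) about a state in $\mathcal N$, with $\Omega$ held fixed. Let $\mathcal L$ be, respectively, $\bar L_p$, the linearization of (9) at $p$, or $L_p$. Then*
$$\|\partial_\tau f-\mathcal Lf\|_{s-1}\le C\delta\|f\|_s,\qquad \tfrac d{d\tau}\|\partial^sf\|_0^2\le-\|\partial^sf\|_0^2+C\|f\|_{s-1}^2.\tag{10}$$

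*Proof.* Apply the full tensor $\partial^l$ of derivatives of order $l\ge s$ to (8), pair with $\partial^lz$, and integrate by parts. The boundary term is nonpositive because $R\min w_i>1$. The terms with one derivative on $\mathcal A^iE_i-V$ contribute at most
$$-2l(\min w_i-C\delta)\|\partial^lz\|_0^2.$$
The other terms of top order contribute $C\|\partial^lz\|_0^2$. Both constants are independent of $l$. For the terms containing $\partial^lE$ and $\partial^lV$, this follows from (7) and $\|\partial^lIf\|_0\le\|\partial^lf\|_0$.

In each remaining product, every factor has at most $l-1$ derivatives and at most one has more than $l-3$. These products are bounded in $L^2$ by a polynomial in $\|z\|_{l-1}$ without constant term. For large $s$ and small $\delta$, the total coefficient of $\|\partial^lz\|_0^2$ is at most $-2$ for all $l\ge s$. Induction on $l$ gives the uniform bounds.

The same calculation with $l=s$ gives (10). For differences and linearizations it uses $\|z\|_{s+1}\le\delta$.

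In (2), the later balls of radius $R$ lie in the interior of the domain of dependence of an earlier one. So continuation follows from Cauchy stability over a unit time, which involves only finitely many derivatives. ∎

**Lemma 7** (Spectrum). *Each $\mathcal L$ generates a semigroup on $H^l$ for $s-4\le l\le s$. It decays exponentially on an invariant complement of a finite dimensional space of polynomials, on which the eigenvalues are real. The nonnegative eigenvalues of $\bar L_p$ are, with multiplicity, the nonnegative numbers among $-2p_1-\alpha\cdot w$. Only $\alpha=(0,0,n)$ and $\alpha=(0,n,0)$ occur. The corresponding generalized eigenvectors are odd under reflection of the first axis.*

*Proof.* The equation is symmetric hyperbolic with an outflow boundary, up to a bounded operator of finite rank. Polynomials of degree less than $l$ form an invariant subspace. The quotient has norm $\|\partial^lf\|_0$, which decays like $e^{-\tau}$ by the energy estimate. So the spectrum of $e^{\mathcal L}$ outside the disc of radius $e^{-1}$ comes from the polynomials.

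On polynomials, $\mathcal A^i\partial_i$ lowers the degree and $(Wy)\cdot\partial$ multiplies $y^\alpha$ by $\alpha\cdot w$. Hence $\mathcal L$ is triangular. Apart from the constants $(K',0)$, only the monomials $c_{231}=y^\alpha$ can have a nonnegative diagonal entry. By (3), both $w_1$ and $w_2+w_3$ exceed $-2p_1$. So $\alpha_1=\alpha_2\alpha_3=0$. Finally, $c_{231}$ changes sign under the reflection. ∎

For $\kappa\ge0$, let $P_>$ and $P_=$ be the spectral projections of $\mathcal L$ for the eigenvalues $>\kappa$ and $=\kappa$. On an interval $[\tau_0,\tau_1]$ set
$$[f]_l^2=\int_{\tau_0}^{\tau_1} e^{-2\kappa\tau}\|f\|_l^2\,d\tau,\qquad d_0=e^{-\kappa\tau_0}\|f(\tau_0)\|_s,\qquad d_1=e^{-\kappa\tau_1}\|P_>f(\tau_1)\|_s.$$

**Lemma 8** (Dichotomy). *If $f$ satisfies (10) and $\delta$ is small depending on $\kappa$, then*
$$[f-P_=f]_{s-1}\le C(d_0+d_1+\delta[f]_s),\qquad [f]_s\le C(d_0+d_1+[P_=f]_s).\tag{11}$$
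*If $f$ is bounded on $[\tau_0,\infty)$ and $\kappa>0$ is not an eigenvalue, then*
$$\|P_>f(\tau_0)\|_s\le C\delta\|f(\tau_0)\|_s.\tag{12}$$

*Proof.* Use Duhamel's formula in $H^{s-1}$, backwards from $\tau_1$ for $P_>f$ and forwards from $\tau_0$ for $(1-P_>-P_=)f$. Young's inequality gives the first estimate. The energy inequality gives $[f]_s\le C(d_0+[f]_{s-1})$, and hence the second. For (12), let $\tau_1\to\infty$, so that $d_1\to0$, and evaluate the backward formula at $\tau_0$. ∎

### 4.2 A Lyapunov inequality

Call $p$ *resonant* if $\bar L_p$ has the eigenvalue zero. The resonant points form a locally finite family of geodesics in $\mathcal K$. Call $p$ *simply resonant* if this eigenvalue is simple and the $p_i$ are distinct. The other resonant points form a discrete set.

Near a simply resonant point with $\alpha=(0,0,n)$, the resonant set is $\{v=n+1\}$, where
$$v=(p_2-p_1)/(p_1+p_2).$$
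We regard $v$ as a function of the eigenvalues of $K_0$. For $\alpha=(0,n,0)$, exchange the indices 2 and 3.

**Proposition 9.** *Let $F=H$. If $p$ is simply resonant we also allow $F=v$, and if $p$ is not resonant we also allow $F=0$. Every state in $\mathcal N$ on $[\tau_0,\tau_1]$ satisfies*
$$F(K_0)\Big|_{\tau_0}^{\tau_1}+c\,|K_0(\tau_1)-K_0(\tau_0)|+c\int_{\tau_0}^{\tau_1}J^2\,d\tau\le C\big(J(\tau_0)+J(\tau_1)\big).\tag{13}$$
*If a state stays in $\mathcal N$ on a half line, with all higher norms bounded, then it converges smoothly to a Kasner state at the infinite end.*

*Proof. Normal form.* If $p_1\le0$, let $z_e$ be the even part of $z$ under reflection of the first axis. Since $p_1$ is a simple eigenvalue, this reflection fixes $K_0$, and $\Pi z=\Pi z_e$. If $p_1>0$, set $z_e=z$. By the proof of Lemma 7, $e^{\sigma\bar L_K}z_e$ decays exponentially, uniformly for $K$ near $p$ in the commutant. Define
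$$\Lambda_Kz=\int_0^\infty\Pi e^{\sigma\bar L_K}z_e\,d\sigma,\qquad \tilde K=K_0+\Lambda_{K_0}z.$$
Then $\Lambda_K\bar L_K=-\Pi$. By the resolvent identity, $\Lambda_K$ is twice differentiable in $K$, at the cost of one derivative of $z$ each time. So (9) gives
$$\partial_\tau\tilde K=\mathfrak q(z)+O(\delta J^2),\qquad |\tilde K-K_0|\le CJ.\tag{14}$$
Here $\mathfrak q$ is a matrix valued quadratic form. It is bounded on $H^{s-1}$ and equivariant under the three coordinate reflections.

Take $\kappa=0$ and let $\mathcal C$ be the range of $P_=$. We claim that $dF_p\circ\mathfrak q$ is negative definite on $\mathcal C$. Granting this,
$$\partial_\tau F(\tilde K)\le-c\|P_=z\|_s^2+CJ\|z-P_=z\|_{s-1}+C\delta J^2.$$
Integrate and use (11) and $|\partial_\tau\tilde K|\le CJ^2$. This proves (13). On a half line we get $\int J^2<\infty$. Then $\tilde K$ converges, and $z\to0$ by the higher bounds and interpolation. The Hamiltonian constraint puts the limit in $\mathcal K$.

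*The sign on $\mathcal C$.* We evaluate $\mathfrak q$ on exact solutions. Suppose $2p_1+nw_3=0$, and set $j=n+1$ and $w=w_3$. Consider the Gowdy metrics
$$g=e^{2\mu}(-dt^2+dx^2)+t\big(e^P(dx_1+Q\,dx_2)^2+e^{-P}dx_2^2\big),\qquad t=e^{-w\tau},\qquad\phi=\tau.$$
With $\mathsf D=t\partial_t$, the equations (1) reduce to
$$\begin{aligned}
\mathsf D^2P-t^2P_{xx}&=e^{2P}\big((\mathsf DQ)^2-t^2Q_x^2\big),\\
\mathsf D^2Q-t^2Q_{xx}&=-2\big(\mathsf DP\,\mathsf DQ-t^2P_xQ_x\big),
\end{aligned}$$
and a quadrature for $\mu$. Since $N=wte^\mu$, the quadrature gives
$$H=\frac{3w}4+\frac1w+\frac w4\big(v^2+t^2P_x^2+t^2e^{2P}Q_x^2\big),\qquad v^2=(\mathsf DP)^2+e^{2P}(\mathsf DQ)^2.$$
The eigenvalues of $K$ on the $x_1x_2$-plane are $\frac w2(1\mp v)$, so this $v$ is the one defined above. The Kasner solution $p$ is $P=-j\log t$, $Q=0$.

Let $\zeta=x/t$ and let $T_j$ be the Chebyshev polynomial. On functions of $\zeta$, the operator $\mathsf D^2-t^2\partial_x^2$ has eigenfunctions $T_k$ with eigenvalues $k^2$. Therefore $Q=\epsilon t^jT_j(\zeta)$ solves the equations to first order in $\epsilon$. At second order, the source for $P$ is the polynomial
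$$(jT_j-\zeta T_j')^2-(T_j')^2=j^2T_j^2-(1-\zeta^2)(T_j')^2-j\zeta(T_j^2)'.$$
Its $T_0$-coefficient is its mean over $\zeta=\cos\vartheta$. The means of the first two terms cancel. The last term is $-j^2\cos\vartheta\,\sin(2j\vartheta)/\sin\vartheta$, with mean $-j^2$. Solving the Cauchy problem at $t=1$, we obtain exact solutions that are smooth in $\epsilon$ on compact sets and satisfy
$$\begin{aligned}
P&=-j\log t+\epsilon^2\big(-\tfrac12j^2\log^2t+\text{polynomial}(\zeta)\big)+O(\epsilon^4),\\
Q&=\epsilon t^jT_j(\zeta)+O(\epsilon^3).
\end{aligned}$$
On the timeline $x=0$, the $\epsilon^2$-coefficients of $v$ and $H$ are $-j^2w\tau+O(1)$ and $-\frac12j^3w^2\tau+O(1)$.

We now pass to states. To leading order $\zeta=wy_3$. In the Gram–Schmidt frame, the first order terms of $u$ are multiples of $jT_j-\zeta T_j'$ and $T_j'$, so they are independent of $\tau$ at fixed $y$. Our frame differs by a rotation in the 12-plane. To first order, the $U$-derivative of its angle is a polynomial in $\zeta$ plus a function of $\tau$. Since $U\zeta^k=kw\zeta^k$, we can take the angle to be a polynomial in $\zeta$, with constant term fixed by $K_{12}(0)=0$.

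Thus $K_0=p+\epsilon^2K_2+\dots$ and $z=\epsilon z_1+\epsilon^2z_2+\dots$, with $z_1$ independent of $\tau$. So $z_1\in\mathcal C$. It is nonzero, because $c_{231}-c_{312}$ is a nonzero multiple of $T_j'$ and is unaffected by the rotation at this order.

Reflecting the first axis changes the sign of $\epsilon$, so $z_2$ is even. It solves $\partial_\tau z_2=\bar L_pz_2+\text{const}$ and is therefore bounded. By (14), $K_2=\tau\mathfrak q(z_1)+O(1)$. Comparison gives $dH(\mathfrak q(z_1))<0$, and $dv(\mathfrak q(z_1))<0$ in the simply resonant case.

If $\dim\mathcal C=2$, then $n'w_2=nw_3=-2p_1$ with $n,n'\ge1$. By (3), $nn'<4$, so we may assume $n=1$. Under reflection of the third axis, the mode just constructed is even. The mode with the indices 2 and 3 exchanged is odd. The two therefore span $\mathcal C$ and are orthogonal for the invariant form $\operatorname{tr}\mathfrak q$. This proves the claim. ∎

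## 5 Ancient solutions

**Definition 10.** A solution with a timeline $\gamma$ *emanates from $p$* if, for some $R'>2H(p)$, the Euclidean ball of radius $R'$ embeds in the slices, centered on $\gamma$, so that $(m,K,a)\to(\delta,p,0)$ smoothly as $\tau\to-\infty$.

By (5), the developments of the balls $B_\tau(2H(p))$ increase as $\tau\to-\infty$. We continue the solution in them. For a nonzero $\tau$-independent covector $\zeta$ at $\gamma$, define its decay rates
$$r_\pm(\zeta)=-\lim_{\tau\to\pm\infty}\tau^{-1}\log|\zeta|.$$

**Theorem 11** (Rigidity). *Let a solution emanate from $p$.*

1. *For all sufficiently negative $\tau$, the ball $B_\tau(2H(p))$ is regular, with limit $q\in G_p$.*
2. *Either $H(q)<H(p)$ or the solution is Kasner.*
3. *$r_+(\zeta)\le r_-(\zeta)$ for all $\zeta\ne0$.*

The third statement is needed to carry the second through an induction.

### 5.1 Killing fields

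**Lemma 12.** *Let a solution emanate from $p$. Let $\xi_0$ be a $\tau$-independent vector at $\gamma$ with $|\xi_0|=o(e^{\kappa\tau})$ as $\tau\to-\infty$, for some $\kappa>\max(0,-2p_1)$. For sufficiently negative $\tau$, it extends to a Killing field $\xi$ of $g$ with $\xi\phi=0$, on a tube of radius greater than $2H(p)$. All these fields commute with a frame whose state tends to $p$.*

*Proof.* We first construct the frame. The connection one-forms $\varpi$ of $m$ in a Fermi frame satisfy $\partial_\tau\varpi=\nabla W*\text{frame}$. The tube is preserved by the backward flow along timelines, and $W\ge w>0$ on it. So $\tau$-independent covariant tensors decay exponentially towards the future. Duhamel's formula and induction on $l$ bound $\nabla^l\varpi(\tau)$ in terms of initial values and of the suprema of $|\nabla W|,\dots,|\nabla^{l+1}W|$ before time $\tau$.

Start at time $\sigma$ with the Gram–Schmidt frame of the given embedding, and let $\sigma\to-\infty$ along a subsequence. In the limit frame, $\varpi\to0$ with all derivatives as $\tau\to-\infty$. Fix $R\in(2H(p),R')$ and impose the rotation gauge. Then $u\to p$ smoothly.

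Now move the base timeline in the direction $\xi_0$, keeping the frame and $\Omega$ fixed. Let $\xi$ be the variation field of the exponential coordinates. Its components solve
$$(y\cdot\partial)\xi^i=C^i_{jk}\xi^jy^k,\qquad \xi(0)=\xi_0.$$
The variation of the state is $f=\xi u$, so $\|f\|_s\le C|\xi_0|$. It solves the linearization of (8). For our $\kappa$ we have $P_>=P_==0$, and $d_0\to0$ as $\tau_0\to-\infty$. So (11) gives $f=0$.

By (7), the variations of $E_i$ and $U$ vanish too. This says $[\xi,E_i]=[\xi,U]=0$. Hence $\xi$ preserves $N^{-2}g$ and the spacetime differential of $\log N$. The constant $\xi\log N$ is bounded by $|a||\xi_0|\to0$, so it is zero. ∎

The formula for $\partial_\tau\varpi$ also shows that a state which is bounded for $\tau\le0$ and describes a Kasner solution has $z=0$.

### 5.2 The Ehlers transformation

We recall the reduction in [G, S]. A solution with a spacelike Killing field $\xi=\partial_x$ and $\xi\phi=0$ has the form
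$$g=\lambda^{-1}\hat g+\lambda(dx+A)^2.$$
If the three dimensional quotient is contractible, there is a twist potential $\omega$ with $dA=\lambda^{-2}*_{\hat g}d\omega$. Then (1) is equivalent to the following: $Z=\omega+i\lambda$ is a wave map into the hyperbolic upper half plane, and
$$\Box_{\hat g}\phi=0,\qquad \mathrm{Ric}_{\hat g}=\frac{d\lambda^2+d\omega^2}{2\lambda^2}+2\,d\phi^2.$$
So $Z'=-1/Z$, with the same $\hat g$ and $\phi$, defines another solution. Primes will refer to it.

Write $\hat g=\hat N^2(-d\tau^2+\hat m)$. Then $\hat N^2=\lambda N^2$, and $\hat m$ is the quotient metric of both $m$ and $m'$. Set $\psi=dZ/\lambda$, and let $*$ be the Hodge star of $-d\tau^2+\hat m$. With spacetime differentials,
$$d\log N=d\log\hat N-\tfrac12\operatorname{Im}\psi,\qquad d\log|\xi|=\operatorname{Im}\psi-d\log\hat N,\qquad |\xi|\,dA=*\operatorname{Re}\psi.\tag{15}$$
Thus $(\hat m,d\log\hat N,\psi)$ determines the local geometry of the slices. For (2) with $\xi=\partial_{x_1}$, the metric $\hat m$ has expansion rates $w_2,w_3$, and $\psi=-2ip_1d\tau$. Changing the sign of this $\psi$ replaces $p$ by $\beta_1p$.

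Finally, with $\vartheta=\arg Z\in(0,\pi)$,
$$\psi'=e^{-2i\vartheta}\psi,\qquad d\vartheta=\sin\vartheta\,\operatorname{Im}(e^{-i\vartheta}\psi).\tag{16}$$
The same formulas hold with primed and unprimed quantities exchanged.

### 5.3 Proof of Theorem 11

We use induction on the cardinality of $G_p$.

*Step 1. The case $p_1\ge0$.* Perron's theorem and Lemma 12 give three independent Killing fields with $|\xi_i|=e^{(w_i+o(1))\tau}$ on $\gamma$. They commute with the frame. So they span a Lie algebra, and $|[\xi_i,\xi_j]|\le C|\xi_i||\xi_j|$ on $\gamma$.

No nonzero vector has exponent greater than $w_1$. Hence $\xi_1$ is central. Since $w_2+w_3=w_1+2p_1$, the bracket $[\xi_2,\xi_3]$ vanishes if $p_1>0$ and is a multiple of $\xi_1$ if $p_1=0$.

Suppose that multiple is nonzero, so the solution is of Bianchi type II. The momentum constraint makes $\xi_1$ an eigenvector of $K$. Its eigenvalue $K_1$ and the normalized structure constant $\nu$ satisfy
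$$\partial_\tau K_1=\tfrac12\nu^2,\qquad \partial_\tau\nu=-2K_1\nu.$$
Thus $4K_1^2+\nu^2$ is constant. It tends to zero at $-\infty$, a contradiction.

So the algebra is abelian and the solution is Kasner. In that case $r_+(\zeta)$ and $r_-(\zeta)$ are the minimum and the maximum of the $w_i$ with $\zeta_i\neq0$. All three statements hold.

*Step 2. Transforming the past.* Now let $p_1<0$. Since $w_1>-2p_1$, Lemma 12 gives a Killing field $\xi$ with exponent $w_1$. This eigenvalue is simple, so $\xi/|\xi_0|$ tends smoothly to $\pm\partial_{y_1}$ on the tube.

For $\tau_0$ very negative, $\mathcal S=\{y_1=0,\ |y|<R,\ \tau\le\tau_0\}$ is transverse to $\xi$ and carries the reduced solution. Let $M$ be the corresponding solution on $\mathcal S\times\mathbb R$. It contains a tube of the given solution of radius greater than $2H(p)$.

We have $\psi\to-2ip_1d\tau$. So on $\gamma$, as $\tau\to-\infty$, the function $\lambda$ decays exponentially and $d\omega/d\tau=o(\lambda)$. Choose the additive constant so that $\omega\to0$. Then $\omega=o(\lambda)$, that is, $\vartheta\to\pi/2$ on $\gamma$. By (16) this convergence holds smoothly on all of $\mathcal S$, and $\psi'\to2ip_1d\tau$.

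On each slice, rescale $x$ and use the radial gauge for $A'$. Then (15) shows that $M'$ emanates from $\beta_1p$. Since $H(\beta_1p)<H(p)$, the theorem holds for $M'$. Let $q'$ be its limit.

*Step 3. The future of $M'$.* Decrease $\tau_0$ so that the cylinder $\{\tau=\tau_0\}$ in $M'$ is regular. By uniqueness, its development is invariant under translation in $x$. So the development has the form $\mathcal S_+\times\mathbb R$. The quotient $\mathcal S_+$ retracts along timelines onto a disc, and $Z'$ extends to it.

On $\gamma$, the norm $|\xi|$ eventually grows at a positive exponential rate. The Killing and Codazzi identities give $|\partial_\tau\nabla\xi|\le C|\nabla W||\xi|$ for the components in a Fermi frame. Since $\nabla W\to0$, it follows that $|\nabla\xi|=o(|\xi|)$. By Perron's theorem, the direction of $\xi$ approaches one eigenspace of $K$. Call its eigenvalue $q_1'$, which need not be the smallest.

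A Killing field is determined by its first jet through a linear transport equation. Hence, on balls of any fixed radius, the normalized $\xi$ is smoothly asymptotic to a translation in this eigenspace. Therefore $\psi'\to-2iq_1'd\tau$, and the geometry of $(\hat m,d\log\hat N)$ tends to that of the Kasner quotient with rates $w_2(q'),w_3(q')$.

*Step 4. Transforming back.* Use $Z=-1/Z'$ to define a solution on $\mathcal S_+\times\mathbb R$. Its causal curves project to causal curves of $\hat g$. Such a curve has an endpoint whenever its projection has one, because its fibre speed is locally bounded. So this solution is a globally hyperbolic development of the cylinder $\{\tau=\tau_0\}$ in $M$.

If $q_1'=0$, then (16) gives $\psi\to0$ smoothly. Otherwise, on $\gamma$,
$$d\vartheta'/d\tau=-q_1'\sin2\vartheta'+o(1).$$
At late times $\vartheta'$ can cross a compact interval without zeros of $\sin2\vartheta'$ in only one direction, and it cannot remain there. So it converges to $0$, $\pi/2$ or $\pi$. By (16), $\psi\to\mp2iq_1'd\tau$ smoothly on balls of any fixed radius.

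These balls are relatively compact, since they have the same projections as the balls of $M'$. By (15) and Lemma 5, the slices converge to $q=q'$ or $q=\beta_1q'$, and some late ball is regular. In particular $q\in Gp$.

The causal past of that ball meets $\{\tau=\tau_0\}$ in a relatively compact set. By (5) in the quotient, past directed causal curves do not leave $M$. By (5) in $M$, this set lies in the domain of dependence of $B_\tau(2H(p))$ for sufficiently negative $\tau$. So that ball is regular.

*Step 5. Comparing the two ends.* Covectors that annihilate $\xi$ are measured by $\hat m$. They have the same rates in $M$ and $M'$, so they satisfy $r_+\le r_-$ by induction. On these covectors, $r_-$ takes exactly the values $w_2(p),w_3(p)$, and $r_+$ takes exactly the values $w_2(q),w_3(q)$.

Order both pairs so that $w_3\le w_2$. A covector with $r_-=w_3(p)$ shows $w_3(q)\le w_3(p)$. A covector with $r_+=w_2(q)$ shows $w_2(q)\le w_2(p)$. Now (3) gives $|q_1|\le|p_1|=-p_1$, and then
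$$H(q)\le H(p),\qquad \max_iw_i(q)\le w_1(p).$$
This completes statement 1. If $\zeta(\xi)\ne0$, then $|\zeta|\ge|\zeta(\xi)|/|\xi|$. Hence $r_-(\zeta)=w_1(p)\ge r_+(\zeta)$, which proves statement 3.

Finally suppose $H(q)=H(p)$. Then the inequalities for $w_2$, $w_3$ and $q_1$ are equalities, and $q=p$. Since $H(q')\le H(\beta_1p)<H(p)$, we must have $q'=\beta_1p$. By induction, $M'$ is Kasner.

On $M'$, the components of $\nabla\xi$ are then constant along $\gamma$ and tend to zero at $-\infty$. So $\xi$ is a translation. It has the same exponent at both ends, so it is an eigenvector, and $\omega'$ is constant. Moreover $\lambda'\to0$ as $\tau\to\infty$, while $q\neq q'$ requires $\vartheta'\to\pi/2$. Hence $\omega'=0$. Then $\omega=0$ and $M$ is Kasner. ∎

## 6 Big bang solutions

### 6.1 Leaving a Kasner solution

Take $\delta$ so small that $R>2H(K_0)$ on $\mathcal N$, and that $p$ is the only constant state in $\mathcal N$ with exponents in $Gp$.

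**Proposition 13.** *Suppose pointed slices converge to $p$, with states $u_n(0)\to p$. Suppose $u_n$ first reaches $\partial\mathcal N$ at a finite time $\tau_n$. Then a subsequence of $u_n(\tau_n+\cdot)$ converges, smoothly on compact subsets of $(-\infty,0]$, to a solution that emanates from $p$ and is not Kasner.*

*Proof.* Cauchy stability gives $\tau_n\to\infty$. By Lemma 6 the trajectories lie in a compact subset of $C^\infty$. By (13), $\int_0^{\tau_n}J^2$ is bounded. So whenever $\sigma_n\to\infty$ with $\sigma_n\le\tau_n$, a subsequence of $u_n(\sigma_n+\cdot)$ converges to a solution that emanates from some Kasner state.

Pass to a subsequence along which the trajectories converge in the Hausdorff metric. Let $\Theta$ be the compact set of points with $z=0$ in the limit. It contains $p$ and all the past limits just mentioned. We show $\Theta=\{p\}$.

*$\Theta$ is ordered by $H$.* If $q\in\Theta$ is approached before $q'\in\Theta$, then (13) gives
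$$H(q')+c|q-q'|\le H(q).$$
So $H$ embeds $\Theta$ in $\mathbb R$.

*$\Theta$ is countable.* If $q'$ is near $q$, then by (13) the integral of $J^2$ between the two visits is small. With the uniform bounds, the states stay $C^\infty$-close to $q$ in between. So Proposition 9 applies there with $q$ in place of $p$. If $q$ is not resonant, use $F=0$. If $q$ is simply resonant and $q'$ is resonant, use $F=v$. In both cases $q'$ has the same eigenvalues as $q$, so $H(q')=H(q)$ and $q'=q$. Thus the nonresonant, the simply resonant and the remaining points of $\Theta$ each form a discrete set.

*Consecutive points lie in one orbit.* Suppose $q,q'\in\Theta$ are distinct and no point of $\Theta$ lies between them. Take a limit at times between the two visits at which $H(K_0)$ equals $\frac12(H(q)+H(q'))$. This limit is not Kasner, by the remark after Lemma 12. Its past and future limits belong to $\Theta$ and lie weakly between $q$ and $q'$. By Theorem 11 they are distinct and $G$-equivalent. So they are $q$ and $q'$.

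The continuous map $H(\Theta)\to\mathcal K/G$ therefore extends to an interval by making it constant on each gap. Its image is connected and countable in a metric space, so it is a point. By the choice of $\delta$, $\Theta=\{p\}$.

The limit at the times $\tau_n$ thus emanates from $p$. It meets $\partial\mathcal N$, so it is not Kasner. ∎

### 6.2 Proof of Theorem 2 a) and b)

We prove the following by induction on the cardinality of $G_p$.

> For every $\eta>0$ there are $n$ and $C$ such that every slice $n$-close to $p$ is $C$-regular, with limit within $\eta$ of $G_p$.

Suppose this fails for some $\eta$. Then there are slices converging to $p$ such that the $n$-th violates the conclusion with $C=n$. Choose frames with $u_n(0)\to p$, and take $\delta$ small compared with $\eta$.

If $u_n$ never reaches $\partial\mathcal N$, it exists for all time and converges, by Lemma 6 and Proposition 9. Convergence on the ball of radius $R$ implies convergence on all balls, by (5) and Cauchy stability. The slice is then $C$-regular with a fixed $C$, and its limit is within $\eta$ of $p$. This is impossible for large $n$.

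So Proposition 13 applies. By Theorem 11, the limiting solution contains a regular ball at a fixed negative time, with limit $q\in G_p$ and $H(q)<H(p)$. At some finite later time, its slice is as close to $q$ as the induction hypothesis for $q$ requires. By Cauchy stability, the same is true for the $n$-th solution when $n$ is large.

The $n$-th timeline now consists of three parts. On the first, the state is in $\mathcal N$. The second has bounded length, and the solutions converge on it. The third is covered by the induction hypothesis. So these slices are $C$-regular with a fixed $C$, and their limits are within $\eta$ of $G_q\subset G_p$. This contradiction completes the induction.

Since $\eta$ is arbitrary in the hypothesis for $q$, we have also shown:

> $(*)$ In the situation of Proposition 13, along a subsequence, the limits $q_n$ of the slices satisfy $\limsup H(q_n)<H(p)$.

The set $\{H\le H_*\}\subset\mathcal K$ is compact, so $n$ and $C$ can be chosen uniformly on it. Here we use that near any point only finitely many elements of $G$ are relevant. They act continuously, and $G_p$ stays close to $G_{p'}$ for $p'$ near $p$, apart from points with the same value of $H$ as $p$. The induction produces only $p$ itself and points with strictly smaller $H$.

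For general data, Cauchy stability shows that the level set of $\phi$ through $x$ is a slice close to $p$. This proves a).

For b), $C$-regularity, (4) and $H=\frac12\operatorname{tr}W$ give, on every timeline and for $\tau'\ge\tau$,
$$m(\tau')\ge c\,e^{c(\tau'-\tau)}m(\tau),\qquad e^{-C(\tau'-\tau)}\le N(\tau')/N(\tau)\le Ce^{-c(\tau'-\tau)}.$$
Hence $t=\int_\tau^\infty N$ is comparable to $N$ and tends to zero uniformly. By (1), $\mathrm{Scal}_g=-2N^{-2}$. The Gauss, Codazzi and Einstein equations express $N^2\mathrm{Riem}_g$ through the quantities bounded in Definition 4. This gives the curvature estimates.

The timelines embed $\{(\tau,x):\tau\ge\phi(x)\}$ in the spacetime. Since $\Sigma$ is compact, a future causal curve from $\Sigma$ can leave this set only as $\tau\to\infty$. But then the scalar curvature diverges along it. So the set is the whole future of $\Sigma$, and $\tau\to\infty$ on every future inextendible causal curve.

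The length of such a curve is controlled by $\int\max N\,d\tau<\infty$. Its speed in a fixed metric on $\Sigma$ decays exponentially. A future $C^2$ extension would contain a timelike curve that leaves the development with bounded scalar curvature, which is impossible. ∎

### 6.3 Proof of Theorem 2 c)

A slice is a pair $(h,\mathbf k)$ satisfying
$$\operatorname{div}\big(\mathbf k-(\operatorname{tr}\mathbf k)h\big)=0,\qquad 2N^{-2}=\mathrm{Scal}_h+(\operatorname{tr}\mathbf k)^2-|\mathbf k|^2>0,$$
where the second formula defines $N$. So the set $\mathcal D$ of slices in c) is separable and completely metrizable.

The function $H(q)$ on $\mathcal D\times\Sigma$ is upper semicontinuous, by Cauchy stability and a) applied at late times. Its points of continuity are therefore residual. By the Kuratowski–Ulam theorem, it suffices to show that no exponent is negative at a point of continuity.

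Suppose $q_1<0$ at such a point. Apply Section 4 with $q$ in place of $p$. Let $f_0$ have $K_{12}=K_{21}=y_3$ and all other components zero. Under the linear flow, $K_{12}=e^{-w_3\tau}y_3$, the component $X$ is constant in $y$, and
$$\partial_\tau c_{231}=-2q_1c_{231}-e^{-w_3\tau}.$$
So $c_{231}$ grows like $e^{-2q_1\tau}$. Choose $\kappa\in(0,-2q_1)$ that is not an eigenvalue. Then $P_>f_0\ne0$. Take $\delta$ so small that $f_0$ violates (12).

Consider the slices at times $\sigma_n\to\infty$, scaled so that $N=1$ on the timeline. There $h$ tends to the Euclidean metric on every fixed ball. The tensor $y_3(dy_1\otimes dy_2+dy_2\otimes dy_1)$ is divergence free for the Euclidean metric. By Lemma 14, after an arbitrarily small change of the $n$-th slice, there are divergence free tensors $\chi_n$ on all of $\Sigma$ that converge to it on $|y|\le2R$.

Add $\epsilon_n\chi_n$ to $\mathbf k-(\operatorname{tr}\mathbf k)h$, keep $h$, and solve for $N$. This gives a second slice. The limit of $\chi_n$ is traceless, orthogonal to $\operatorname{diag}q$, and zero at the origin. So $N$ and the rotation gauge change by $o(\epsilon_n)$. The difference of the two states, divided by $\epsilon_n$, therefore tends to $f_0$. By (12), at least one of the two states reaches $\partial\mathcal N$.

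Choose the changes and the $\epsilon_n$ so small that, evolved back to the initial time, both sequences converge to the original point of $\mathcal D$. By continuity, their limiting values of $H$ tend to $H(q)$. This contradicts $(*)$. ∎

## 7 Discussion and outlook

Kasner solutions with a negative exponent are unstable, but their singularity is stable. At the scale of the horizon, every transition is modelled on a solution obtained from (2) by finitely many Ehlers transformations. This holds for ordinary bounces and for arbitrarily degenerate spikes alike.

The proof gives no explicit value of $n$ and no rate of convergence. In c) we obtain nonnegative exponents on a residual set of timelines. Strict positivity on a set of full measure is plausible, but is not proved here.

The vacuum equations are not covered. They correspond to the ideal boundary of $\mathcal K$, where the sequence of reflections is generically infinite and the induction has no starting point. The mechanism of Lemma 12 uses only $w_1>-2p_1$, which also holds for nonflat vacuum Kasner solutions. It may therefore help to describe individual vacuum spike transitions.

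## Appendix A. Perturbing the momentum constraint

This appendix is independent of the rest of the paper. All tensors are smooth and symmetric unless stated otherwise.

**Lemma 14.** *Let $\Sigma$ be closed, and let $B'\Subset B$ be concentric coordinate balls.*

1. *Every pair $(h,\chi)$ with $\operatorname{div}_h\chi=0$ is a smooth limit of such pairs in which the metric is real analytic in its normal coordinates.*
2. *If $h_n\to\delta$ on $\bar B$ and $\operatorname{div}_\delta\chi=0$, then there are $\chi_n\to\chi$ on $\bar B$ with $\operatorname{div}_{h_n}\chi_n=0$.*
3. *If $h$ is analytic, every divergence free tensor on $B$ is a limit in $C^\infty(\bar B')$ of divergence free tensors on $\Sigma$.*

*Proof.* The operator $\mathcal PY=\operatorname{div}(\mathcal L_Yh)$ is elliptic and self-adjoint, and its kernel consists of the Killing fields. The orthogonal projection onto divergence free tensors is
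$$\chi\mapsto\chi-\mathcal L_{\mathcal P^{-1}\operatorname{div}\chi}\,h.$$

For 1, run the Ricci flow for a short time. The metric becomes analytic [B]. Killing fields are preserved, and the dimension of $\ker\mathcal P$ is upper semicontinuous, so this dimension is constant for small times. The projection is therefore continuous in the flow time. Apply it to $\chi$.

For 2, use the same formula with the Dirichlet inverse of $\mathcal P$ on $B$.

For 3, let $S$ be a distribution supported in $\bar B'$ that annihilates all divergence free tensors on $\Sigma$. Its projection is zero, so $S=\mathcal L_Yh$ for a distribution $Y$. This $Y$ is a smooth Killing field on $B\setminus\bar B'$. On a simply connected analytic Riemannian manifold, a Killing field on a connected open subset extends to the whole manifold [No]. Let $\tilde Y$ be the extension to $B$. Then $S=\mathcal L_{Y-\tilde Y}h$ with $Y-\tilde Y$ compactly supported in $B$. So $S$ annihilates every divergence free tensor on $B$, and the Hahn–Banach theorem gives the claim. ∎
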